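\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\db}{\mathbf{db}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Probe}{\textsc{Probe}}
\newcommand{\Down}{\textsc{Down}}
\newcommand{\Test}{\textsc{Test}}

\begin{document}

\title{The complexity of ranked enumeration and of sorting $X+Y$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies the time needed to list the answers of an acyclic conjunctive query in increasing order of a sum of real weights. The known algorithms spend logarithmic time on each answer. For the query $R(x)\wedge S(y)$ the task is to sort $X+Y$, the $n^2$ pairwise sums of two lists of $n$ numbers. Whether this can be done in time $o(n^2\log n)$ has been asked since the 1970s.

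We show that it can. A Las Vegas algorithm sorts $X+Y$ in expected time $O(n^2(\log\log n)^2)$ on a real RAM that has no rounding instruction. The proof rests on a combinatorial property of sums. Their differences may have many orders of magnitude, but for almost every sum $x+y$, the ones that matter can be read from two short lists, one attached to $x$ and one to $y$.

As a consequence, the $k$ lightest answers of any acyclic join query can be listed in order in expected time $O(|\db|\log|\db|+k\log\nu+k(\log\log k)^2)$, where $\nu$ is the number of distinct values in the join columns. The cost per answer is thus sublogarithmic for products of relations, and whenever $\nu=k^{o(1)}$.
\end{abstract}

\tableofcontents

\section{Introduction}

Acyclic conjunctive queries are understood well enough that their complexity is measured down to logarithmic factors. Yannakakis~\cite{Yan81} proved them tractable. Papadimitriou and Yannakakis~\cite{PY99} extended this to queries with inequalities, at the price of a factor $\log^2|\db|$. Durand and Grandjean~\cite{DG06} removed that factor, and showed that the answers can be produced one at a time with linear delay. Together with Bagan, they then obtained constant delay for the free-connex queries~\cite{BDG07}.

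These algorithms choose the order of the output. Often the user chooses it: tuples have weights, the weight of an answer is the sum of the weights of its tuples, and light answers must come first. This is \emph{ranked enumeration}. For acyclic join queries it can be done with logarithmic delay~\cite{TAG20,DK21}. (Rankings by a minimum or a maximum are treated in~\cite{CT25}.) Sorting the input is unavoidable. But the output may be far larger than the input, and it is natural to ask whether every answer must pay a logarithm too.

The question is already difficult for the query $R(x)\wedge S(y)$, as noted in~\cite{DK21}. There it becomes the problem of \emph{sorting $X+Y$}: given two lists of $n$ real numbers, sort their $n^2$ pairwise sums. This problem is attributed to Berlekamp, was studied in~\cite{HPSS75,Fre76}, and is Problem~41 of the Open Problems Project~\cite{DMO}. Fredman~\cite{Fre76} proved that $O(n^2)$ comparisons suffice. Lambert~\cite{Lam92} and Steiger and Streinu~\cite{SS95} gave explicit algorithms with this number of comparisons. Kane, Lovett and Moran~\cite{KLM19} showed that $O(n\log^2 n)$ linear tests are enough. To our knowledge, however, the best running time has remained the obvious $O(n^2\log n)$. Faster general sorting methods exist for integers that fit in a machine word~\cite{HT02} and for machines that can round a real number~\cite{Han20}. They are not available in the usual real RAM, where sorting $N$ unrelated numbers takes time $\Omega(N\log N)$.

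In this paper we sort $X+Y$ in that model in expected time
\[
O\big(n^2(\log\log n)^2\big).
\]
The result also holds for lists of different lengths (Theorem~\ref{thm:main}). In Section~\ref{sec:queries} we deduce that the first $k$ answers of an acyclic join query can be listed by increasing weight at an amortized cost of $O(\log\nu+(\log\log k)^2)$ per answer. Here $\nu$ is the number of distinct values in the join columns. For products of relations the term $\log\nu$ disappears. We do not remove it for arbitrary joins, and we do not reach $O(n^2)$ for $X+Y$. Section~\ref{sec:natural} gives three further applications.

\medskip

The method has two parts. The first (Section~\ref{sec:scales}) is combinatorial. To place $x+y$ among the other sums, one has to know at which order of magnitude to look, and a binary search over all orders of magnitude is too slow. We prove that, for almost all sums, polylogarithmically many candidates depending on $x$ alone or on $y$ alone suffice. The proof passes from pairs to long tuples, in the manner of the Kikuchi graphs of~\cite{WEM19} and of their use for locally correctable codes~\cite{KM24}.

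The second part (Section~\ref{sec:finger}) replaces the missing rounding instruction. From a sample of near-equalities between sums, we learn integer fingerprints for $x$ and for $y$ whose sum identifies $x+y$ up to a prescribed error. This is related to the replacement of real weights by bounded ones~\cite{FT87}, to inference from sampled comparisons~\cite{KLM19}, and to almost linear hashing~\cite{BDP08}. Searching over precisions by hashing goes back to the tries of~\cite{Wil83,BBPV09}.

\section{Preliminaries}

\subsection{Weighted queries and tables of sums}

A \emph{join query} is a conjunction of relational atoms in which all variables are free. It is \emph{acyclic} if its atoms can be arranged in a tree so that the atoms containing any given variable are connected. A \emph{join variable} is one that occurs in at least two atoms. In a \emph{weighted database} every tuple has a real weight. An answer selects one tuple for each atom, and its weight is the sum of their weights. The query is always regarded as fixed.

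Let $x_1\le\dots\le x_m$ and $y_1\le\dots\le y_n$ be real numbers. Their \emph{table of sums} has $N=mn$ \emph{cells} $e=(i,j)$, with \emph{values} $v(e)=x_i+y_j$. A \emph{line} is a row or a column of the table. To sort the table is to list its cells by nondecreasing value.

\subsection{Model of computation and basic tools}

We use a real RAM with unit cost. Real registers support $+,-,\times,/$ and comparison. Integer registers hold $O(\log N)$ bits, support the usual arithmetic, and serve as addresses. An integer can be converted to a real, but no instruction converts a real to an integer. A uniformly random integer in a range of size $N^{O(1)}$ is drawn in one step. Our sorting and enumeration algorithms are always correct; only their running time is random. Logarithms are binary, and $\log\log k$ is read as $1$ for $k<4$.

Four known results are used.

\begin{enumerate}
\item[(T1)] A set of $t$ integers from $\{1,\dots,N\}$ can be preprocessed in expected time $O(t\log N)$ so that predecessor and successor queries take time $O(\log\log N)$~\cite{Wil83}.

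\item[(T2)] Let $B$ be a real matrix with $p$ columns and $z$ nonzero entries. The orthogonal projection of a vector $a$ onto the row space of $B$ can be computed exactly with $O(p(z+p))$ real operations. Indeed, the conjugate gradient method~\cite{HS52}, applied to $B^{T}Bw=B^{T}Ba$ from $w=0$, stays in the row space and terminates within $p$ iterations.

\item[(T3)] The $k$ smallest elements of a heap-ordered binary tree can be found, unsorted, in time $O(k)$~\cite{Fre93}.

\item[(T4)] For an acyclic join query, after $O(|\db|\log|\db|)$ preprocessing, the answers can be listed by nondecreasing weight with delay $O(\log|\db|)$~\cite{TAG20,DK21}.
\end{enumerate}

Until the end of Section~\ref{sec:main} we fix a table with $m\le n$, and put
\[
L=\lceil\log N\rceil,\quad \ell=L^4,\quad \delta=L^{-12},\quad H=L^{36},\quad K=H^3L^3,
\]
\[
\kappa=3KL,\qquad W=4\kappa\ell^2+1 .
\]
All of $\ell,1/\delta,H,K,\kappa,W$ are polylogarithmic in $N$. If $m<K$, merging the $m$ rows with a heap takes time $O(N\log\log N)$. We therefore assume that $m\ge K$, that $N$ is large, and that the values are not all equal.

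\section{Translating sorting into a search among scales}

We first reduce sorting to the location of each cell in a sorted sample. We then organize the sample according to the lengths of its gaps.

\subsection{Splitters}

Choose each cell independently with probability $1/K$, and add the cells $(1,1)$ and $(m,n)$. Repeat if more than $3N/K$ cells are obtained. The resulting set $Z$ is the set of \emph{splitters}. Sort it as $z_1,z_2,\dots$, in time $O(N)$.

Order all cells by value, breaking ties by index. A fixed run of $\kappa$ consecutive cells is missed with probability at most $e^{-3L}$ in one trial, and a trial is accepted with probability at least $1/2$. So the following holds with probability at least $1-1/N$:
\begin{equation}\label{eq:Z}
\parbox{0.85\textwidth}{every real interval that contains the values of exactly $s$ splitters contains the values of at most $\kappa(s+1)$ cells.}
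\end{equation}
Our algorithm never needs more than $O(NL)$ expected time, whatever $Z$ is. In the analysis we may thus fix a set $Z$ that satisfies~(\ref{eq:Z}).

The intervals $[v(z_k),v(z_{k+1})]$ are the \emph{gaps}. To \emph{locate} a cell is to find a gap that contains its value.

\begin{lemma}\label{lem:locate}
Once all cells are located, the table can be sorted in time $O(N\log\log N)$.
\end{lemma}

\begin{proof}
A cell whose value is an endpoint of its gap is output next to that splitter. The interior of each gap holds at most $\kappa$ cells, which we sort by merge sort.
\end{proof}

\subsection{Clusters and the tree of scales}

Let $\gamma(e)=0$ if $v(e)$ is the value of a splitter. Otherwise, let $\gamma(e)$ be the length of the gap that contains $v(e)$.

For $\lambda>0$, cut the sequence of splitters at every gap longer than $\lambda$. The pieces are the \emph{$\lambda$-clusters}. A cell \emph{lies in} a cluster if its value is between the first and the last value of the cluster, inclusive. Thus $e$ lies in some $\lambda$-cluster if and only if $\gamma(e)\le\lambda$.

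Let $\lambda_0$ be half the least positive gap length. As long as some gap is longer than $\lambda_k$, let $\lambda_{k+1}$ be twice the least length of such a gap. Then $\lambda_{k+1}>2\lambda_k$, and
\begin{equation}\label{eq:leaf}
\text{every gap longer than $\lambda_k$ has length at least $\lambda_{k+1}/2$.}
\end{equation}
The \emph{tree of scales} is a balanced binary tree whose leaves are the intervals $(\lambda_k,\lambda_{k+1}]$, in order. It has depth at most $L$. We identify a node $S$ with the union $(\alpha,\beta]$ of the leaves below it. The letters $\alpha$ and $\beta$ always denote the ends of the node under discussion. At the root, $Z$ is a single $\beta$-cluster, and each $\alpha$-cluster consists of splitters of equal value.

Let $A_S$ be the array, from left to right, of the gaps whose length belongs to $S$. These are the gaps that divide the $\beta$-clusters into $\alpha$-clusters.

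Suppose that the $\beta$-cluster of a cell is known. In many cases, $O(\log W)$ comparisons then find its $\alpha$-cluster, or its gap if it has no $\alpha$-cluster. The next definition names the remaining cases.

\begin{definition}\label{def:light}
A cell $e$ is \emph{light} on the node $S=(\alpha,\beta]$ if it lies in a $\beta$-cluster $D$ and one of the following holds:
\begin{enumerate}
\item[(a)] $e$ lies in an $\alpha$-cluster $C$ with $|C|\le|D|/W$;
\item[(b)] $\gamma(e)\in S$, and $D$ contains at least $W$ gaps of $A_S$.
\end{enumerate}
The set of cells that are light on $S$ is denoted by $E_S$.
\end{definition}

Note that a cell that is light of type~(b) on $S$ is light of type~(b) on every ancestor of $S$.

\begin{lemma}\label{lem:book}
After $O(N)$ expected preprocessing time, we can compute:
\begin{enumerate}
\item the $\lambda$-cluster of a given splitter, for any $\lambda$, in time $O(L)$;
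\item given a node $S$ and a splitter $z$, the position of $z$ among the gaps of $A_S$, in time $O(\log\log N)$; if the $\beta$-cluster of $z$ is known, this gives its $\alpha$-cluster;
\item given a cell $e$, in time $O(L^3)$, a set $G(e)$ of $O(L^2)$ nodes that contains the root, is closed under taking parents, and contains every node on which $e$ is light.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first item, use a balanced tree that stores the maxima of the gap lengths. For the second, apply (T1) to the indices of the gaps in each $A_S$. Each gap occurs in at most one array per depth, so this costs $O(|Z|L^2)=O(N)$.

For the third, locate $e$ by binary search. Let $w(\lambda)$ be the size of the $\lambda$-cluster of $e$, or $1$ if there is none. This function is nondecreasing and at most $N$. Let $G(e)$ consist of the root and of the nodes with $w(\beta)\ge2w(\alpha)$. This set is closed under taking parents and has at most $L$ nodes at each depth. Both types of lightness imply $w(\beta)\ge2w(\alpha)$. A traversal from the root finds $G(e)$ with $O(L^2)$ evaluations of $w$.
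\end{proof}

\section{Scales of a table of sums}\label{sec:scales}

This section contains the combinatorial part of the proof. It shows that the nodes on which a cell is light can almost always be predicted from its row alone or from its column alone.

\begin{example}
Let $X=\{\varepsilon^{2i}:i\le n\}$ and $Y=\{\varepsilon^{2j+1}:j\le n\}$, with $\varepsilon$ very small. The differences between sums have about $2n$ orders of magnitude. Yet the position of the sum $\varepsilon^{2i}+\varepsilon^{2j+1}$ is governed by two of them, one given by its row and one by its column. In a general table, small differences also arise from cancellation in $x-x'+y-y'$, and such a description is no longer evident.
\end{example}

\begin{definition}
A line is \emph{dense} for $S$ if more than a fraction $1/\ell^2$ of its cells belong to $E_S$. Let $F_S$ be the set of cells of $E_S$ such that neither their row nor their column is dense for $S$.
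\end{definition}

\begin{proposition}\label{prop:cover}
$\sum_S|F_S|=O(N/L)$, where $S$ ranges over all nodes of the tree of scales.
\end{proposition}

We need two lemmas. The first says that a light cell can be exchanged for many other cells at a controlled distance.

\begin{lemma}\label{lem:targets}
Fix $S=(\alpha,\beta]$. To every $e\in E_S$ one can assign a nonempty set $\Gamma(e)$ of cells so that:
\begin{enumerate}
\item $\alpha<|v(e)-v(f)|\le N\beta$ for all $f\in\Gamma(e)$;
\item for every closed interval of length $\alpha$, the sum of $1/|\Gamma(e)|$ over the cells $e\in E_S$ with value in that interval is at most $1/\ell^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be the $\beta$-cluster of $e$. Its diameter is at most $N\beta$.

In type~(a), put $\Gamma(e)=D\setminus C$. These splitters are at distance more than $\alpha$ from $v(e)$, and there are at least $(W-1)|C|$ of them. By~(\ref{eq:Z}), at most $2\kappa|C|$ cells lie in $C$. Together they contribute at most $2\kappa/(W-1)$.

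In type~(b), $D$ has at least $W+1$ $\alpha$-clusters. Let $\Gamma(e)$ be the union of those that do not contain an endpoint of the gap of $e$. Again these splitters are at distance more than $\alpha$ from $v(e)$, and there are at least $W-1$ of them. The at most $\kappa$ cells in the interior of this gap contribute at most $\kappa/(W-1)$.

An interval of length $\alpha$ meets the range of at most one $\alpha$-cluster, and at most two gaps longer than $\alpha$. The total is at most $4\kappa/(W-1)=1/\ell^2$.
\end{proof}

A \emph{state} is a tuple $\sigma=(i_1,\dots,i_\ell;j_1,\dots,j_\ell)$ of $\ell$ rows and $\ell$ columns, with repetitions allowed. There are $N^\ell$ states. The value of $\sigma$ is
\[
v(\sigma)=x_{i_1}+\dots+x_{i_\ell}+y_{j_1}+\dots+y_{j_\ell}.
\]
We say that $\sigma$ \emph{meets} a set of cells if one of the $\ell^2$ cells $(i_a,j_b)$ belongs to it. A state is described by only $\ell\log N$ bits, although it contains $\ell^2$ cells. The next lemma exploits this difference.

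\begin{lemma}\label{lem:states}
For a uniformly random state $\sigma$,
\[
\sum_S\Pr[\sigma\text{ meets }E_S]=O(\ell L^3).
\]
\end{lemma}

\begin{proof}
Let $b(\sigma,r)$ be the number of states whose value is within distance $r$ of $v(\sigma)$. Say that $\sigma$ \emph{doubles} on $S=(\alpha,\beta]$ if
\[
b(\sigma,3N\beta)\ge2\,b(\sigma,\alpha/2).
\]

\begin{fact}\label{fact:double}
If $\alpha<|v(\sigma)-v(\sigma')|\le2N\beta$, then $\sigma$ or $\sigma'$ doubles on $S$.
\end{fact}

Indeed, the balls of radius $\alpha/2$ around the two values are disjoint. Both lie in the ball of radius $3N\beta$ around either value. So the state whose small ball contains fewer states doubles.

Fix $S$. Call a state a \emph{source} if it meets $E_S$ and does not double on $S$. For each source, choose one position $(a,b)$ with $e=(i_a,j_b)\in E_S$. Replacing $(i_a,j_b)$ by the cells of $\Gamma(e)$ gives $|\Gamma(e)|$ distinct states. The source sends weight $1/|\Gamma(e)|$ to each of them. All of them double, by Lemma~\ref{lem:targets}(1) and Fact~\ref{fact:double}.

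We claim that a state $\tau$ receives total weight at most $1$. The sources that send to $\tau$ have values within $N\beta$ of $v(\tau)$. None of them doubles, so by Fact~\ref{fact:double} their values are pairwise within $\alpha$. Consider those that chose a given position $(a,b)$. They agree with $\tau$ outside the entries $i_a$ and $j_b$. Hence each is determined by its cell $e$, and the values of these cells lie in an interval of length $\alpha$. By Lemma~\ref{lem:targets}(2), they send at most $1/\ell^2$ together. There are $\ell^2$ positions, which proves the claim.

So there are no more sources than doubling states, and
\[
\Pr[\sigma\text{ meets }E_S]\le2\Pr[\sigma\text{ doubles on }S].
\]

It remains to count the nodes on which a fixed state doubles. The nodes of one depth are disjoint intervals, each with $\beta>2\alpha$. List them in increasing order. If $(\alpha',\beta']$ comes at least $L+4$ places after $(\alpha,\beta]$, then $\alpha'\ge2^{L+3}\beta$, and so $\alpha'/2\ge3N\beta$. Now $b(\sigma,r)$ is nondecreasing in $r$ and lies between $1$ and $N^\ell$. Thus $\sigma$ doubles on at most $\ell L$ nodes in each residue class of places modulo $L+4$. Over all depths, it doubles on at most $\ell L(L+4)(L+1)$ nodes.
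\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
Let $f_S=|F_S|/N$. In every line, at most a fraction $1/\ell^2$ of the cells belong to $F_S$. In particular $f_S\le1/\ell^2$.

In a random state, each position $(a,b)$ holds a cell of $F_S$ with probability $f_S$. Two different positions both do so with probability at most $f_S/\ell^2$. If they share $a$ or $b$, this follows from the bound on lines; otherwise it follows from independence. By the Bonferroni inequality,
\[
\Pr[\sigma\text{ meets }F_S]\ge\ell^2f_S-\frac{\ell^4}{2}\cdot\frac{f_S}{\ell^2}=\frac{\ell^2f_S}{2}.
\]
Since $F_S\subseteq E_S$, Lemma~\ref{lem:states} gives $\sum_Sf_S=O(L^3/\ell)=O(1/L)$.
\end{proof}

\section{Fingerprints of real sums}\label{sec:finger}

We shall have to solve the following problem on various subtables.

\bigskip

\noindent\textsc{Near-Cell}\\
\begin{tabular}{rp{0.78\textwidth}}
\textbf{Input:}& a table of sums with a set $I$ of $p$ rows and a set $J$ of $q$ columns, where $pq\le N$; a nonempty set $T$ of its cells; a real $\lambda>0$.\\
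\textbf{Output:}& a structure that answers \emph{probes}. A probe for a cell $e$ either fails or returns some $t\in T$ with $|v(t)-v(e)|\le\lambda$.
\end{tabular}

\bigskip

Call $e$ \emph{near} if such a cell $t$ exists. With a rounding instruction, one would hash $\lfloor x_i/\lambda\rfloor+\lfloor y_j/\lambda\rfloor$. In our model these integers cannot be computed in bounded time, because $x_i/\lambda$ can be arbitrarily large. Instead, we first replace the input by numbers of bounded size that satisfy most of the same near-equalities.

\begin{lemma}\label{lem:probe}
A structure for \textsc{Near-Cell} can be built in time $O((q+p^2)L^{25}+|T|L^{12})$. Each probe takes constant time, and the expected number of near cells on which the probe fails is $O(\delta pq)$.
\end{lemma}

\begin{proof}
Sort $T$ and divide it greedily into groups. The first cell of a group is its \emph{leader}. A new group starts at the first value that exceeds the value of the current leader by more than $\lambda$. Thus groups have diameter at most $\lambda$, and leaders are more than $\lambda$ apart. If a group has a member within $\lambda$ of $v(e)$, then its first or its last member is within $\lambda$ of $v(e)$.

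For a near cell $e$, take the first cell of $T$ within $\lambda$ of $v(e)$, and let $t(e)$ be the leader of its group. During preprocessing we can compute $t(e)$ by binary search. It suffices that a probe finds $t(e)$ among a constant number of leaders.

Let $\chi(i,j)\in\mathbb Z^{I\cup J}$ have entries $1$ at $i$ and at $j$, and $0$ elsewhere. Let $\xi\in\mathbb R^{I\cup J}$ have entries $x_i/\lambda$ and $y_j/\lambda$. For a near cell $e$ put $w_e=\chi(e)-\chi(t(e))$. Then
\begin{equation}\label{eq:near}
|\ip{\xi}{w_e}|\le2 .
\end{equation}
We view $e$ as an edge on $J$ that joins the column of $e$ to the column of $t(e)$. It may be a loop.

\medskip

\noindent\emph{Step 1: eliminating the columns.}
Draw $h=16qL/\delta$ independent uniform cells, and form the multigraph of those that are near. We decompose it by ball growing~\cite{Awe85}. Grow a breadth-first ball in the remaining graph until the number of edges leaving it is at most $\delta$ times the number of edges inside it. Remove the ball and repeat. Each added layer multiplies the number of inner edges by more than $1+\delta$. So we obtain a partition of $J$ into rooted trees of depth $O(L/\delta)$, which cuts at most $\delta h$ sampled edges.

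Consider a fixed partition of $J$ that cuts more than $2\delta pq$ of all the near cells. By the Chernoff bound, it cuts at most $\delta h$ sampled edges with probability at most $e^{-\delta h/4}=e^{-4qL}$. There are at most $2^{qL}$ partitions. Hence, with probability at least $1-1/N$, our partition cuts at most $2\delta pq$ near cells.

Let $e,e'$ be two cells whose columns lie in the same tree. Add to $\chi(e)-\chi(e')$ the vectors $\pm w_f$ for the edges $f$ of the tree path between these columns, with the signs that cancel all coordinates in $J$. Call the result $u(e,e')$. It is an integer vector supported on $I$, of $\ell_1$-norm $O(L/\delta)$. For a near cell $e$ that is not cut, put $u_e=u(e,t(e))$. By~(\ref{eq:near}),
\begin{equation}\label{eq:u}
|\ip{\xi}{u_e}|=O(L/\delta).
\end{equation}

\medskip

\noindent\emph{Step 2: sampling relations between the rows.}
Draw $p/\delta$ new independent uniform cells. Let $B$ be the matrix whose rows are the vectors $u_e$ of those that are near and not cut. Let $U\subseteq\mathbb R^I$ be its row space. Call a cell $e$ \emph{explained} if it is near, is not cut, and satisfies $u_e\in U$.

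Among $p/\delta+1$ vectors of $\mathbb R^I$, at most $p$ lie outside the span of the others. By symmetry, a fresh uniform cell is near, not cut and unexplained with probability at most $\delta$. Together with Step~1, this shows that the expected number of unexplained near cells is $O(\delta pq)$.

\medskip

\noindent\emph{Step 3: a bounded copy of the input.}
Let $\pi$ be the orthogonal projection onto $U$, and let $\xi_I$ be the restriction of $\xi$ to $I$. Put $\Delta=N^{cp}$, where $c$ is a sufficiently large absolute constant. We need two bounds:
\begin{enumerate}
\item[(i)] $\|\pi\xi_I\|\le\Delta$;
\item[(ii)] for integer vectors $\rho$ and $u$, the number $\ip{\rho-\pi\rho}{u}$ is zero or has absolute value at least $1/\Delta$.
\end{enumerate}
Both are trivial if $U=0$. Otherwise, the nonzero eigenvalues of $B^TB$ are at most $N^{O(1)}$, and their product is a positive integer. So each is at least $N^{-O(p)}$. By~(\ref{eq:u}) we have $\|B\pi\xi_I\|=\|B\xi_I\|\le N^{O(1)}$, and (i) follows. For (ii), let $B_0$ consist of rows of $B$ that form a basis of $U$. The entries of $\pi=B_0^T(B_0B_0^T)^{-1}B_0$ have the common denominator $\det(B_0B_0^T)\le N^{O(p)}$.

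Choose $\rho$ uniformly in $\{1,\dots,N^3\}^I$. Define $\varphi\in\mathbb R^{I\cup J}$ as follows. On the rows,
\[
\varphi_I=\pi\xi_I+\Delta^3(\rho-\pi\rho).
\]
The root of the $k$-th tree gets the value $k\Delta^6$. The other columns are determined, from the roots down, by the equations $\ip{\varphi}{w_f}=\ip{\xi}{w_f}$ for the tree edges $f$. Write $\varphi(i,j)=\varphi_i+\varphi_j$.

Each $|\varphi_i|$, and the distance from each $\varphi_j$ to the value of its root, is at most $N^{O(1)}\Delta^3\le\Delta^4$. Hence $|\varphi(e)|\le\Delta^7$ for all cells $e$.

The linear forms given by $\varphi$ and $\xi$ agree on $U$ and on the vectors of the tree edges. Therefore
\begin{equation}\label{eq:copy}
\varphi(e)-\varphi(e')=\frac{v(e)-v(e')}{\lambda}\qquad\text{whenever }u(e,e')\in U .
\end{equation}
In particular, $|\varphi(e)-\varphi(t(e))|\le2$ for every explained cell $e$.

We claim that, with probability at least $1-1/N$, all distinct leaders $t,t'$ satisfy $|\varphi(t)-\varphi(t')|\ge1$. If their columns lie in different trees, the difference is at least $\Delta^6-4\Delta^4$. Otherwise let $u=u(t,t')$. If $u\in U$, use~(\ref{eq:copy}). If $u\notin U$, then $\ip{\rho-\pi\rho}{u}=\ip{\rho}{u-\pi u}$ is a nonzero linear form in $\rho$, so it vanishes with probability at most $N^{-3}$. When it does not vanish, it contributes at least $\Delta^2$ in absolute value to $\varphi(t)-\varphi(t')$, by (ii). The other terms contribute $O(\Delta L/\delta)$, by (i) and~(\ref{eq:near}). A union bound over at most $N^2$ pairs proves the claim.

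\medskip

\noindent\emph{Step 4: hashing.}
Let $M=|T|/\delta$. Let $\eta$ be a power of $1/2$ with $\Delta^{-8}\le\eta\le\Delta^{-7}/2$. Choose $\theta$ uniformly among the multiples of $\eta$ in $[1/2,1)$. For $a\in I\cup J$ put
\[
g(a)=\lfloor\theta\varphi_a\rfloor\bmod M,\qquad\text{and}\qquad g(i,j)=(g(i)+g(j))\bmod M .
\]
Store each leader $t$ in slot $g(t)$ of an array of length $M$. A probe for $e$ reads the seven slots $g(e)-3,\dots,g(e)+3$ modulo $M$. It fails if they hold more than $21$ leaders. Otherwise it compares $v(e)$ with the first and last member of each of their groups. It returns a member within $\lambda$ of $v(e)$, and fails if it finds none.

Modulo $M$, the number $g(e)$ differs from $\theta\varphi(e)$ by an amount in $(-2,0]$. So if $e$ is explained, $t(e)$ is in one of the seven slots.

Conversely, let $t$ be a leader and put $d=|\varphi(t)-\varphi(e)|$. It can be in these slots only if $\theta d$ is within $5$ of a multiple of $M$. If $d\le M/2$, this forces $d\le10$. By Step~3, at most $21$ leaders are that close. If $d>M/2$, then $\theta d$ is uniform on an arithmetic progression of step at most $1$ that fills an interval of length $d/2>M/4$. It is then within $5$ of a multiple of $M$ with probability $O(1/M)$. So the probe fails on a given explained cell with probability $O(|T|/M+1/N)=O(\delta)$.

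\medskip

\noindent\emph{Running time.}
Step~1 takes time $O(qL^2/\delta)$. The matrix $B$ has $O(pL/\delta^2)=O(pL^{25})$ nonzero entries, so the two projections take time $O(p^2L^{25})$ by (T2). The numbers $\Delta$ and $\theta$ are built with $O(pL)$ operations.

For a row $i$, reduce the real number $\theta\varphi_i$ modulo $M$ by adding or subtracting $2^kM$ for decreasing $k$. This takes $O(\log\Delta)=O(pL)$ operations. Do the same once for $\theta\Delta^6$; the residues of the roots follow by repeated addition. The residue of any other column is obtained in constant time from the residue of its parent, those of two rows, and the term $\theta\ip{\xi}{w_f}$, which is bounded by~(\ref{eq:near}). Finally, the integer part of a number in $[0,M)$ is found by binary search in time $O(L)$. Sorting $T$ and filling the array take time $O(|T|L^{12})$.
\end{proof}

\section{The complexity of sorting $X+Y$}\label{sec:main}

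The plan is to find, for each cell $e$, a deep node of the tree of scales that contains $\gamma(e)$. Walking down from the root would take up to $L$ steps. By Proposition~\ref{prop:cover}, the search can be confined to two subtrees of polylogarithmic size. By Lemma~\ref{lem:probe}, a node can be examined without visiting its ancestors. So $O(\log\log N)$ steps will suffice.

\begin{theorem}\label{thm:main}
Given two sorted lists of $m$ and $n$ real numbers, their $N=mn$ pairwise sums can be sorted in expected time $O(N(\log\log N)^2)$. In particular, $X+Y$ can be sorted in expected time $O(n^2(\log\log n)^2)$ for any two lists $X,Y$ of $n$ real numbers.
\end{theorem}

The rest of this section proves the theorem.

\subsection{Preprocessing}

\paragraph{Lists.}
In every line, draw $\ell^2L$ independent uniform cells $e$. The \emph{list} of the line is the union of their sets $G(e)$. It is a subtree of the tree of scales that contains the root and has $O(L^{11})$ nodes. Store it in sorted form. Also store a recursive decomposition of it: a piece with more than one node is split, by deleting an edge, into two pieces each having at most three quarters of its nodes. This is possible because the tree is binary. By Lemma~\ref{lem:book}, all lists are built in time $O(nL^{12})=O(N)$.

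\paragraph{Strips.}
To a node $S$ we attach two subtables. One consists of the rows that list $S$ and all the columns. The other consists of all the rows and the columns that list $S$. Empty subtables are ignored. Each list entry records the index of its line in the subtable. The total number of cells in all subtables is $O(NL^{11})$.

Transposing if necessary, a subtable has $a$ rows and $q$ columns with $a\le q$, and $q\ge m\ge K$. We divide its rows into \emph{strips}.
\begin{itemize}
\item If $a<H^2$, each row is a \emph{thin} strip.
\item Otherwise we form $H$ \emph{thick} strips of nearly equal heights. Each height $p$ satisfies $H\le p\le2q/H$.
\end{itemize}
Thus a node has at most $2H^2$ strips.

\paragraph{Marked cells.}
Cut each row of each strip into blocks of $H$ consecutive cells, the last one possibly shorter. \emph{Mark} one uniformly random cell in each block. A given set of $c$ cells of a strip receives no mark with probability at most $e^{-c/H}$. There are $O(NL^{11}/H)$ marks in all. We locate each marked cell. If its strip belongs to $S=(\alpha,\beta]$, we also store the $\beta$-clusters of the two endpoints of its gap. This takes time $O(L)$ per mark.

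\paragraph{Probes.}
For each strip of $S$ and each $\lambda\in\{\alpha,\beta\}$, we solve \textsc{Near-Cell} with $T$ the set of marked cells of the strip. In a thin strip no structure is needed. The values along the row are sorted, so it suffices to try the marks in the block of $e$ and in the two adjacent blocks. Such a probe never fails on a near cell. In a thick strip we use Lemma~\ref{lem:probe}. Since $q+p^2\le3pq/H$, the total time is
\[
O\big(NL^{11}(L^{25}+L^{12})/H\big)=O(N).
\]

\medskip

For a cell $e$, the procedure $\Probe(S,\lambda)$ looks for $S$ in the lists of the row and of the column of $e$. It then probes, at precision $\lambda$, the at most two strips of $S$ that contain $e$. It succeeds if one of them returns a cell. This takes time $O(\log\log N)$.

\begin{definition}
A cell $e$ is \emph{served} if the following holds for every node $S$ on which it is light. The node $S$ is in one of the two lists of $e$. Moreover, $\Probe(S,\alpha)$ succeeds if the type is~(a), and $\Probe(S,\beta)$ succeeds if the type is~(b).
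\end{definition}

\begin{lemma}\label{lem:served}
The expected number of cells that are not served is $O(N/L)$.
\end{lemma}

\begin{proof}
We count the pairs $(e,S)$ with $e\in E_S$ for which the condition fails. By Lemma~\ref{lem:book}, there are $O(NL^2)$ pairs with $e\in E_S$ in all.

First, $S$ may be in neither list. Proposition~\ref{prop:cover} bounds by $O(N/L)$ the pairs for which neither line is dense. A dense line misses $S$ with probability at most $(1-\ell^{-2})^{\ell^2L}\le1/N$, which adds $O(L^2)$ pairs in expectation.

Second, $e$ may be in a strip of $S$ without being near. Call a \emph{site} the interior of a gap, or the value of a splitter. There are at most $2|Z|$ sites, and all cells of a site are light on the same nodes. For a site, a node $S$ on which its cells are light, and a strip of $S$, consider the \emph{class} formed by the cells of the strip in that site. There are $O(|Z|L^2H^2)$ classes. A class of size $c$ has no mark with probability at most $e^{-c/H}$, and $ce^{-c/H}\le H$. So the expected total size of the unmarked classes is $O(|Z|L^2H^3)=O(N/L)$. If the class of $e$ has a mark, that mark is within $\gamma(e)$ of $v(e)$. Now $\gamma(e)\le\alpha$ in type~(a) and $\gamma(e)\le\beta$ in type~(b). Hence $e$ is near for the required probe.

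Third, a probe may fail on a near cell. By Lemma~\ref{lem:probe}, this happens to $O(\delta\cdot NL^{11})=O(N/L)$ pairs in expectation.
\end{proof}

\subsection{Examining one node}

Fix a cell $e$. The following observation turns the result of a probe into a cluster.

\begin{fact}\label{fact:endpoint}
If $e$ lies in a $\lambda$-cluster $C$ and $|v(t)-v(e)|\le\lambda$, then every gap containing $v(t)$ has an endpoint in $C$.
\end{fact}

This holds because the gaps on either side of $C$ are longer than $\lambda$. We use two procedures.

\medskip

\noindent $\Down(S,D)$, where $D$ is the $\beta$-cluster in which $e$ lies:
\begin{enumerate}
\item Perform $\lceil\log W\rceil$ steps of binary search for $v(e)$ in $D$. This gives splitters $z_a,z_b\in D$ with $v(z_a)\le v(e)\le v(z_b)$ and $b-a\le\lceil|D|/W\rceil$.
\item Run $\Probe(S,\alpha)$.
\item Among $z_a$, $z_b$ and the endpoints of the gaps of the returned cells, take those in $D$ and compute their $\alpha$-clusters. If $e$ lies in one of them, return it. Otherwise return nothing.
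\end{enumerate}

\noindent $\Test(S)$:
\begin{enumerate}
\item Run $\Probe(S,\beta)$. If $e$ lies in none of the $\beta$-clusters stored with the returned cells, answer \emph{no}. Otherwise let $D$ be the one in which it lies.
\item Answer \emph{yes}, and report $D$, if $\Down(S,D)$ returns nothing. Otherwise answer \emph{no}.
\end{enumerate}

Both take time $O(\log\log N)$, by Lemma~\ref{lem:book}(2). They use no randomness beyond that of the preprocessing.

\begin{lemma}\label{lem:test}
Let $e$ be served.
\begin{enumerate}
\item If $\gamma(e)\le\alpha$, then $\Down(S,D)$ returns the $\alpha$-cluster of $e$. Otherwise it returns nothing.
\item If $\Test(S)$ answers yes, then $\gamma(e)\in S$.
\item If $e$ is light of type~(b) on $S$, then $\Test(S)$ answers yes.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\gamma(e)>\alpha$, there is no cluster to return. So let $e$ lie in the $\alpha$-cluster $C$. If $z_a$ or $z_b$ is in $C$, then $C$ is found. If not, $C$ lies strictly between them, and $|C|\le b-a-1<|D|/W$. Then $e$ is light of type~(a). So $\Probe(S,\alpha)$ succeeds, and $C$ is found by Fact~\ref{fact:endpoint}.

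For the second item, the first step of $\Test$ certifies $\gamma(e)\le\beta$, and item~1 gives $\gamma(e)>\alpha$. For the third, $\Probe(S,\beta)$ succeeds, $D$ is found by Fact~\ref{fact:endpoint}, and $\Down$ returns nothing.
\end{proof}

\subsection{Locating a cell}

\begin{lemma}\label{lem:search}
A served cell is located in time $O((\log\log N)^2)$.
\end{lemma}

\begin{proof}
Run $\Down$ at the root with $D=Z$. If it returns a cluster, then $v(e)$ is the common value of its splitters, and we are done. Otherwise $\gamma(e)$ belongs to the root. We then regard the root as having answered yes, with cluster $Z$.

Next we search each of the two lists of $e$, following its recursive decomposition. We maintain a piece whose top node has answered yes. Initially it is the whole list. We test the lower end of the edge that splits the piece. On yes we keep the lower part, and on no the upper part. Throughout, every listed child of a node of the piece either is in the piece or has answered no. After $O(\log\log N)$ tests the piece is a single node. This node has answered yes, and all its children in the list have answered no.

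By Lemma~\ref{lem:test}(2), the two nodes obtained both contain $\gamma(e)$. Let $S=(\alpha,\beta]$ be the deeper one, and let $D$ be the $\beta$-cluster of $e$ that was reported for it.

\medskip

\noindent\emph{Case 1: $S$ is not a leaf.}
Its children are $(\alpha,\mu]$ and $(\mu,\beta]$ for some $\mu$. Run $\Down((\mu,\beta],D)$. By Lemma~\ref{lem:test}(1), this tells us which child $S'=(\alpha',\beta']$ contains $\gamma(e)$. In either event we also know the $\beta'$-cluster $D'$ of $e$.

We claim that $D'$ contains fewer than $W$ gaps of $A_{S'}$. Otherwise $e$ is light of type~(b) on $S'$, hence on all its ancestors. Since $e$ is served, $S'$ and all its ancestors belong to one of its lists. By Lemma~\ref{lem:test}(3), they all answer yes. The search in that list cannot end at a proper ancestor of $S'$, since such a node has a listed child that answers yes. It ends at a node containing $\gamma(e)$, hence at $S'$ or below. This contradicts the choice of $S$.

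The gap of $e$ is one of these fewer than $W$ gaps. They are consecutive in $A_{S'}$, and Lemma~\ref{lem:book}(2) gives the first and the last. A binary search among them locates $e$.

\medskip

\noindent\emph{Case 2: $S$ is a leaf.}
If $D$ contains fewer than $W$ gaps of $A_S$, we conclude in the same way. Otherwise $e$ is light of type~(b) on $S$, and $\Probe(S,\beta)$ returns a located cell $t$ with $|v(t)-v(e)|\le\beta$. By~(\ref{eq:leaf}), every gap of $A_S$ has length at least $\beta/2$. So at most two of them lie entirely between $v(t)$ and $v(e)$. We find the position of the gap of $t$ relative to $A_S$, and try a constant number of neighbouring gaps of $A_S$.

\medskip

In all, we made $O(\log\log N)$ calls, each taking time $O(\log\log N)$.
\end{proof}

\begin{proof}[End of proof of Theorem~\ref{thm:main}]
The preprocessing takes expected time $O(N)$. Run the procedure of Lemma~\ref{lem:search} on every cell, stop it when its time bound is exceeded, and check the proposed gap with two comparisons. If no correct gap is obtained, locate the cell by binary search in $Z$, in time $O(L)$. This can happen only for cells that are not served. By Lemma~\ref{lem:served}, it costs $O(N)$ expected time in total. Lemma~\ref{lem:locate} completes the sort.
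\end{proof}

\begin{remark}[On the constants]
No attempt was made to reduce the powers of $L$. As they stand, the algorithm improves on ordinary sorting only for astronomically large inputs.
\end{remark}

\section{Application to the ranked enumeration of acyclic queries}\label{sec:queries}

We start with products. In this section the number $k$ of requested answers is not known in advance, and the bounds hold for every $k$.

\begin{lemma}\label{lem:product}
Fix $d$. Given $d$ sorted arrays of reals, and with no further preprocessing, the ways of choosing one entry from each array can be listed by nondecreasing sum, so that the first $k$ are produced in expected time $O(k(\log\log k)^2)$.
\end{lemma}

\begin{proof}
Suppose first that $d=2$ and that $k$ is known. Order the cells by value, breaking ties by $(i,j)$. Let the parent of $(i,j)$ be $(i,j-1)$ if $j>1$, and $(i-1,1)$ if $j=1$ and $i>1$. This is a heap-ordered binary tree, so (T3) finds the set of the first $k$ cells in time $O(k)$. It consists of the first $n_i$ cells of each row $i$, where $n_1\ge n_2\ge\cdots$.

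For $t\ge0$, consider the subtable with rows $2^t\le i<2^{t+1}$ and columns $j\le n_{2^t}$. These $O(\log k)$ subtables cover the $k$ cells. For $t\ge1$, the size of the subtable is at most twice the number of selected cells in the rows $2^{t-1}\le i<2^t$. So their total size is at most $3k$. Sort each of them by Theorem~\ref{thm:main}, discard the cells that were not selected, and merge the results with a heap, in time $O(k\log\log k)$. Finally, number the distinct values and order the ties by radix sort. This takes time $O(k)$, because all indices are at most $k$.

For $d>2$, compute the first $k$ choices from the first $d-1$ arrays, and apply the case $d=2$ to the resulting list and the last array. The order so defined does not depend on $k$. If $k$ is unknown, we can therefore run the algorithm for $k=1,2,4,\dots$ and output only the new part each time.
\end{proof}

\begin{theorem}\label{thm:queries}
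Let $Q$ be an acyclic join query, and let $\db$ be a weighted database. Suppose that the columns of the join variables hold at most $\nu$ distinct values, where $\nu\ge2$. Then the answers can be listed by nondecreasing weight so that the first $k$ are produced in expected time
\[
O\big(|\db|\log|\db|+k\log\nu+k(\log\log k)^2\big).
\]
\end{theorem}

\begin{proof}
Give each atom its own copy of its relation, and delete the tuples that conflict with a repeated variable. Group the tuples of each atom by their values on the join variables, and sort each group by weight. Once all join variables are fixed, the answers form a product of groups, one for each atom. Call such a nonempty product a \emph{block}.

Let $Q'$ be obtained from $Q$ by deleting all variables other than the join variables. It is acyclic. Let $\db'$ have one tuple for each group, with the least weight in that group and a pointer to it. Then $|\db'|\le\nu^{O(1)}$. The answers of $Q'$ on $\db'$ are the blocks, each weighted by its lightest answer. By (T4), we can \emph{open} the blocks in order of that weight, in time $O(\log\nu)$ each.

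In each open block, run the algorithm of Lemma~\ref{lem:product} on demand. Keep the next answer of every open block in a heap, and repeatedly output the minimum. Open a new block whenever the first answer of the most recently opened block is output. This is correct: as long as an unopened block remains, the heap holds an answer that is no heavier than any answer of such a block.

The heap has at most $\nu^{O(1)}$ entries. When $k$ answers have been output, at most $k+1$ blocks have been opened, and they have been asked for at most $2k+1$ answers in total. The bound follows from Lemma~\ref{lem:product}.
\end{proof}

\begin{remark}
Call a query \emph{strict} if one of its atoms contains all its free variables. Durand and Grandjean~\cite{DG06} evaluate strict acyclic queries with inequalities in linear time. Take a conjunction of such queries with pairwise disjoint variables, ranked by a sum of real weights of the values of its free variables. Evaluating and sorting each conjunct, and then applying Lemma~\ref{lem:product}, lists the first $k$ answers in expected time $O(|\db|\log|\db|+k(\log\log k)^2)$.
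\end{remark}

\section{Consequences for some natural problems}\label{sec:natural}

Several familiar problems contain a table of sums.

\begin{corollary}
The following can be done in expected time $O(n^2(\log\log n)^2)$:
\begin{enumerate}
\item sorting the pairwise distances of $n$ points on the real line;
\item multiplying two sums of $n$ monomials $c\,z^{a}$ with real exponents, with like terms collected and the result ordered by exponent.
\end{enumerate}
For fixed $d\ge2$, given $2d$ lists of $n$ reals and a real $t$, the choices of one entry from each list with sum at most $t$, or equal to $t$, can be counted in expected time $O(n^d(\log\log n)^2)$.
\end{corollary}

\begin{proof}
For the first item, sort $X+(-X)$. For the second, sort the sums of the exponents and scan the result. For the last statement, sort each list. Use Lemma~\ref{lem:product} to list in order the $n^d$ sums of the first $d$ lists, and those of the last $d$. Then scan the two results in opposite directions.
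\end{proof}

\section{Conclusion: summary of results and open problems}

The table below gives the cost per output, after the input has been sorted. The new bounds are expected and amortized.

\begin{center}
\begin{tabular}{|l|c|c|}\hline
\textbf{Problem}&\textbf{Previously}&\textbf{This paper}\\ \hline\hline
Sorting $X+Y$&$\log n$&$(\log\log n)^2$\\ \hline
First $k$ answers of a product query&$\log k$&$(\log\log k)^2$\\ \hline
First $k$ answers of an acyclic join query&$\log k$&$\log\nu+(\log\log k)^2$\\ \hline
\end{tabular}
\end{center}

Three questions remain open.

\begin{itemize}
\item Can $X+Y$ be sorted in time $O(n^2)$, to match Fredman's bound on comparisons? Our preprocessing already takes time $O(n^2)$. The remaining factors come from the search for each cell and from the sorting of the gaps.

\item Can the term $\log\nu$ be removed from Theorem~\ref{thm:queries}? Lemma~\ref{lem:states} uses the fact that every row can be combined with every column. This fails for a union of many blocks.

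\item Can the algorithm be made deterministic, or restricted to additions, subtractions and comparisons of reals? Multiplication and division are used in Lemma~\ref{lem:probe}, on numbers of large precision.
\end{itemize}

\begin{thebibliography}{BBPV09}

\bibitem[Awe85]{Awe85}
B.~Awerbuch.
Complexity of network synchronization.
\emph{Journal of the ACM}, 32(4), 1985.

\bibitem[BBPV09]{BBPV09}
D.~Belazzougui, P.~Boldi, R.~Pagh, and S.~Vigna.
Monotone minimal perfect hashing: searching a sorted table with $O(1)$ accesses.
In \emph{SODA}, 2009.

\bibitem[BDG07]{BDG07}
G.~Bagan, A.~Durand, and E.~Grandjean.
On acyclic conjunctive queries and constant delay enumeration.
In \emph{CSL}, 2007.

\bibitem[BDP08]{BDP08}
I.~Baran, E.~D. Demaine, and M.~P\u{a}tra\c{s}cu.
Subquadratic algorithms for 3SUM.
\emph{Algorithmica}, 50(4), 2008.

\bibitem[CT25]{CT25}
N.~Carmeli and N.~Tziavelis.
Fine-grained dichotomies for conjunctive queries with minimum or maximum.
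arXiv:2510.19197, 2025.

\bibitem[DG06]{DG06}
A.~Durand and E.~Grandjean.
The complexity of acyclic conjunctive queries revisited.
arXiv:cs/0605008, 2006.

\bibitem[DK21]{DK21}
S.~Deep and P.~Koutris.
Ranked enumeration of conjunctive query results.
In \emph{ICDT}, 2021.

\bibitem[DMO]{DMO}
E.~D. Demaine, J.~S.~B. Mitchell, and J.~O'Rourke, editors.
\emph{The Open Problems Project}, Problem~41: Sorting $X+Y$ (pairwise sums).

\bibitem[Fre76]{Fre76}
M.~L. Fredman.
How good is the information theory bound in sorting?
\emph{Theoretical Computer Science}, 1(4), 1976.

\bibitem[Fre93]{Fre93}
G.~N. Frederickson.
An optimal algorithm for selection in a min-heap.
\emph{Information and Computation}, 104(2), 1993.

\bibitem[FT87]{FT87}
A.~Frank and \'E.~Tardos.
An application of simultaneous Diophantine approximation in combinatorial optimization.
\emph{Combinatorica}, 7(1), 1987.

\bibitem[Han20]{Han20}
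Y.~Han.
Sorting real numbers in $O(n\sqrt{\log n})$ time and linear space.
\emph{Algorithmica}, 82, 2020.

\bibitem[HPSS75]{HPSS75}
L.~H. Harper, T.~H. Payne, J.~E. Savage, and E.~Straus.
Sorting $X+Y$.
\emph{Communications of the ACM}, 18(6), 1975.

\bibitem[HS52]{HS52}
M.~R. Hestenes and E.~Stiefel.
Methods of conjugate gradients for solving linear systems.
\emph{Journal of Research of the National Bureau of Standards}, 49(6), 1952.

\bibitem[HT02]{HT02}
Y.~Han and M.~Thorup.
Integer sorting in $O(n\sqrt{\log\log n})$ expected time and linear space.
In \emph{FOCS}, 2002.

\bibitem[KLM19]{KLM19}
D.~M. Kane, S.~Lovett, and S.~Moran.
Near-optimal linear decision trees for $k$-SUM and related problems.
\emph{Journal of the ACM}, 66(3), 2019.

\bibitem[KM24]{KM24}
P.~K. Kothari and P.~Manohar.
An exponential lower bound for linear 3-query locally correctable codes.
In \emph{STOC}, 2024.

\bibitem[Lam92]{Lam92}
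J.-L. Lambert.
Sorting the sums $(x_i+y_j)$ in $O(n^2)$ comparisons.
\emph{Theoretical Computer Science}, 103(1), 1992.

\bibitem[PY99]{PY99}
C.~Papadimitriou and M.~Yannakakis.
On the complexity of database queries.
\emph{Journal of Computer and System Sciences}, 58(3), 1999.

\bibitem[SS95]{SS95}
W.~Steiger and I.~Streinu.
A pseudo-algorithmic separation of lines from pseudo-lines.
\emph{Information Processing Letters}, 53(5), 1995.

\bibitem[TAG$^+$20]{TAG20}
N.~Tziavelis, D.~Ajwani, W.~Gatterbauer, M.~Riedewald, and X.~Yang.
Optimal algorithms for ranked enumeration of answers to full conjunctive queries.
\emph{Proceedings of the VLDB Endowment}, 13(9), 2020.

\bibitem[WEM19]{WEM19}
A.~S. Wein, A.~El Alaoui, and C.~Moore.
The Kikuchi hierarchy and tensor PCA.
In \emph{FOCS}, 2019.

\bibitem[Wil83]{Wil83}
D.~E. Willard.
Log-logarithmic worst-case range queries are possible in space $\Theta(N)$.
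\emph{Information Processing Letters}, 17(2), 1983.

\bibitem[Yan81]{Yan81}
M.~Yannakakis.
Algorithms for acyclic database schemes.
In \emph{VLDB}, 1981.

\end{thebibliography}

\end{document}
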